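\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ko}{K^{\circ}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}

\title[Non-archimedean entire curves on surfaces]{Entire curves on surfaces over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

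\begin{document}

\begin{abstract}
We construct Zariski dense non-archimedean entire curves on K3 surfaces with good reduction, disproving a conjecture of Cherry. In the opposite direction, we construct surfaces without entire curves in $\PP^3$ in every degree $d\ge5$, which is the optimal range. Both results hold over $\C_p$ for every prime $p$, and in fact over any complete algebraically closed non-archimedean field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Entire curves are much scarcer over a non-archimedean field than over $\C$. Berkovich proved that curves of positive genus contain none \cite[Section 4.5]{Ber}, and Cherry proved the same for abelian varieties \cite{Ch94}; see also \cite{CR,JV}. These results suggest that non-archimedean entire curves behave like rational curves. They say nothing, however, about simply connected surfaces, and this paper deals with two problems about such surfaces.

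The first is Cherry's conjecture that every entire curve in a K3 surface lies in a rational curve, see \cite{Ch93,Ch09}. Part \ref{Part:K3} shows that it is false. Let $X$ be a K3 surface with good reduction $X_0$, and suppose that $X_0$ is not uniruled and contains a nodal rational curve. We prove that $X$ carries a Zariski dense entire curve as soon as $X_0$ has larger Picard number than $X$ (Theorem \ref{T:K3}). In particular, a K3 surface over a number field with odd Picard number and a nodal rational curve carries Zariski dense $v$-adic entire curves for a set of places $v$ of positive density (Corollary \ref{C:numberfield}). We also obtain smooth quartic surfaces with Zariski dense entire curves in every characteristic (Theorem \ref{T:quartic}). All these curves are smoothings of infinite chains of rational curves on $X_0$.

The second problem is the non-archimedean version of the existence problem in Kobayashi's conjecture: in which degrees does $\PP^3$ contain a surface without entire curves? Examples of large degree over $\C_p$ were found by Ha Huy Khoai \cite{Kh}. When the residue field is uncountable and of characteristic zero, one can lift a very general surface of degree $d\ge5$, which has no rational curves by Clemens' theorem \cite{Cl}. This argument is not available over $\C_p$. In Part \ref{Part:hyp} we show that the answer is $d\ge5$ over every field (Theorem \ref{T:hyp}). The surfaces we construct fill an open set for the non-archimedean topology. We do not prove that they fill a Zariski open set.

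\subsection{Earlier work behind the proofs}
The idea of lifting rigid chains of rational curves from a reduction with larger Picard number is due to Bogomolov, Hassett and Tschinkel \cite{BHT} and to Li and Liedtke \cite{LL}. They use finite chains whose class lifts, and obtain rational curves. We use infinite chains in which no initial segment has a liftable class. Lemma \ref{L:node} is a form of Bloch's semiregularity principle \cite{Bl}.

Degenerations to scrolls were applied to complex hyperbolicity by Ciliberto and Zaidenberg \cite{CZ}. The principle that a limit of entire curves can cross the double locus only at base points of the pencil is familiar from that work and from Duval's hyperbolic sextic \cite{Du}. The passage from entire curves to rational curves over the residue field goes back to \cite{Ber,Ch94}.

\section{Entire curves and their reductions}

This section fixes the notation and explains how an entire curve produces a polynomial curve over the residue field.

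\subsection{Conventions}\label{SS:conventions}
Throughout, $K$ is an algebraically closed field of any characteristic, complete for a non-trivial non-archimedean absolute value. We write $\Ko$ for its valuation ring, $\mm$ for the maximal ideal, and $k=\Ko/\mm$. Reduction modulo $\mm$ is denoted by a bar. We fix a subring $\Lambda\subset\Ko$ with residue field $k$: a coefficient field in equal characteristic, and a copy of the Witt ring $W(k)$ in mixed characteristic.

\begin{dfn}
An entire curve in a projective variety $X$ over $K$ is a non-constant analytic morphism $\A^{1,\an}_K\to X^{\an}$. We say that $X$ is hyperbolic if it contains no entire curve.
\end{dfn}

If $X\subset\PP^n$, an entire curve is given by $n+1$ everywhere convergent power series without common zeros.

\subsection{Reduction on a well chosen disc}
The reductions of these series on a disc may have common zeros. The next lemma finds a disc on which they do not.

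\begin{lemma}\label{L:disc}
Let $f=(f_0:\dots:f_n)$ be an entire curve in $\PP^n_K$. After an affine change of variable and multiplication by a common constant, the $f_i$ belong to $\Ko\langle z\rangle$, and the polynomials $\bar f_i$ have no common zero and define a non-constant morphism $\A^1_k\to\PP^n_k$.
\end{lemma}
\begin{proof}
Let $D=D(a,r)$ be a closed disc with $r\in|K^*|$. Write $(f_0,\dots,f_n)=\sum c_j(z-a)^j$, and let $\delta(D)$ be the largest $j$ for which $\|c_j\|r^j$ is maximal. If we rescale $D$ to the unit disc and normalize $f$, then $\delta(D)$ is the maximal degree of the $\bar f_i$. The smallest such $j$ is the order of their common zero at the center. It equals $\delta(D(a,r'))$ for $r'$ slightly smaller than $r$.

Large discs have $\delta>0$. Choose $D$ for which $\delta=\delta(D)$ is positive and minimal, and rescale and normalize as above. Choose $i$ with $\deg\bar f_i=\delta$, and place the center $0$ at a zero of $f_i$. The coefficient of $z^\delta$ in $f_i$ has absolute value one. Since $c_0\neq0$, there is a smallest $r\in(0,1]$ with $\delta(D(0,r))=\delta$, and $r\in|K^*|$.

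Suppose that the reductions on $D(0,r)$ have a common zero $b$. Its order is $\delta$ by the minimality of $\delta$, and $b\ne0$ by the minimality of $r$. But the reduction of $f_i$ on $D(0,r)$ is a non-zero polynomial of degree $\delta$ that vanishes at $0$, a contradiction. Polynomials without common zeros and of maximal degree $\delta>0$ define a non-constant morphism.
\end{proof}

\part{Entire curves on K3 surfaces}\label{Part:K3}

\section{Infinite chains of rational curves}\label{S:chains}

Here we introduce the infinite chain and identify its smoothings with the affine line. In all of Part \ref{Part:K3}, $R\subset\Ko$ is a complete discrete valuation ring with uniformizer $\varpi\in\mm$ and residue field $k$. For instance, one can take $R=W(k)$ or $R=k[[\varpi]]$.

\subsection{The infinite chain}
Let $C=C_1\cup C_2\cup\cdots$ be the nodal curve over $k$ whose components are copies of $\PP^1$, with coordinates $w_i$, and in which the point $w_i=\infty$ of $C_i$ is glued to the point $w_{i+1}=0$ of $C_{i+1}$. We call this node $q_i$. The scheme $C$ is separated and locally of finite type. Its dualizing sheaf $\omega_C$ has degree $-1$ on $C_1$ and degree $0$ on every other component.

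\begin{lemma}\label{L:acyclic}
If $M$ is a line bundle on $C$ of degree $-1$ on $C_1$ and of degree $0$ on the other components, then $H^j(C,M)=0$ for all $j$.
\end{lemma}
\begin{proof}
By the normalization sequence, the cohomology of $M$ is that of the two-term complex
\[
\prod_{i\ge2}H^0(C_i,M)\longrightarrow\prod_{i\ge1}M|_{q_i},\qquad (s_i)\mapsto\big(s_{i+1}(q_i)-s_i(q_i)\big),
\]
where $s_1=0$. Evaluation at $q_i$ is an isomorphism $H^0(C_{i+1},M)\to M|_{q_i}$. Any prescribed value of the map therefore determines $s_2,s_3,\dots$ recursively, so the map is bijective.
\end{proof}

\subsection{Smoothings}
Let $A$ be an Artin local ring with residue field $k$, and let $\epsilon=(\epsilon_i)_{i\ge1}$ be a sequence in its maximal ideal. Gluing the charts
\[
\Spec A[w_1]\qquad\text{and}\qquad \Spec A[w_i^{-1},w_{i+1}]/(w_i^{-1}w_{i+1}-\epsilon_i),\quad i\ge1,
\]
gives a flat deformation $C(\epsilon)$ of $C$. Over a complete discrete valuation ring, the same formulas define a formal scheme, also denoted by $C(\epsilon)$.

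\begin{lemma}\label{L:standard}
Every flat formal deformation of $C$ over a complete discrete valuation ring with residue field $k$ is isomorphic to some $C(\epsilon)$. If the ring is $R$ and all the $\epsilon_i$ are non-zero, then the generic fiber of $C(\epsilon)$ is the analytic affine line with coordinate $w_1$.
\end{lemma}
\begin{proof}
The sheaf of derivations of $\OO_C$ is the direct image of the sheaf of vector fields on the normalization that vanish over the nodes. It has no higher cohomology. Hence $\Ext^1(\Omega^1_C,\OO_C)=\prod_i k$, with one factor for each node. This group acts simply transitively on the isomorphism classes of extensions of a given $C(\epsilon)$ across a small extension of Artin rings, and it acts by changing the lifts of the $\epsilon_i$. The first assertion follows by induction on the order.

On the generic fiber we have $w_{i+1}=\epsilon_iw_i$. The charts become the disc $|w_1|\le1$ and the consecutive annuli
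\[
|\epsilon_1\cdots\epsilon_{i-1}|^{-1}\le|w_1|\le|\epsilon_1\cdots\epsilon_i|^{-1}.
\]
They exhaust the line because $|\epsilon_i|\le|\varpi|<1$.
\end{proof}

\section{Chains on K3 surfaces}\label{S:deformations}

Let $\mathscr X\to\Spec R$ be a smooth projective family of K3 surfaces, with special fiber $X_0$, and put $X=\mathscr X\otimes_RK$. In this section we map $C$ to $X_0$ (Subsection \ref{SS:admissible}), estimate the dimension of the deformation space of the map (Subsection \ref{SS:ring}), and show that the map does not move inside $X_0$ (Subsection \ref{SS:rigidity}).

\subsection{Admissible chains}\label{SS:admissible}
We call an integral curve $N\subset X_0$ a \emph{nodal rational curve} if its normalization is an unramified morphism $\PP^1\to X_0$ that sends two points $a,b$ to the same point $z$, with distinct tangent directions. A singular rational curve with only ordinary double points is an example.

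\begin{dfn}\label{D:admissible}
A morphism $f:C\to X_0$ is an admissible chain if each $f|_{C_i}$ is the normalization of an integral curve $D_i$, and if there are an integer $n\ge1$ and a nodal rational curve $N$ such that
\begin{enumerate}
\item the curves $D_1,\dots,D_n$ are pairwise distinct; and
\item for every $i\ge n$ we have $D_i=N$, and $q_i$ is the point $b$ of $C_i$ and the point $a$ of $C_{i+1}$.
\end{enumerate}
\end{dfn}

We write $C'=C_1\cup\dots\cup C_n$ and $T=C_{n+1}\cup C_{n+2}\cup\cdots$. The tail $T$ is again an infinite chain, and $f$ is unramified at every point of $T$, including $q_n$.

\subsection{The deformation ring}\label{SS:ring}
A deformation of $f$ over an Artin local $R$-algebra $A$ with residue field $k$ consists of a flat deformation $C_A$ of $C$ and an $A$-morphism $C_A\to\mathscr X_A$ extending $f$.

\begin{prop}\label{P:ring}
The deformations of an admissible chain are pro-represented by a ring of the form
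\[
S=R[[t_1,\dots,t_h]]/(g_1,\dots,g_h).
\]
If $f$ is unramified everywhere, then $S=R$.
\end{prop}
\begin{proof}
Let $L_f=[f^*\Omega^1_{X_0}\to\Omega^1_C]$ be the cotangent complex of $f$. Infinitesimal automorphisms, first order deformations and obstructions lie in $\Ext^j(L_f,\OO_C)$ for $j=0,1,2$ respectively. This requires no properness, see \cite[Chapter III, Section 2]{Il}.

The complex $L_f$ is perfect of amplitude $[-1,0]$, since $C$ is a local complete intersection and $X_0$ is smooth. As $C$ is reduced and $f$ is generically unramified on each component, the dual of $L_f$ has a single cohomology sheaf $N_f$, in degree one. Thus
\[
\Ext^j(L_f,\OO_C)=H^{j-1}(C,N_f).
\]
The sheaf $N_f$ is perfect of rank one, its determinant is $\omega_C\otimes f^*\omega_{X_0}^{-1}\simeq\omega_C$, and it is invertible wherever $f$ is unramified. If $f$ is unramified everywhere, then $N_f\simeq\omega_C$ has no cohomology by Lemma \ref{L:acyclic}, and $S=R$.

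In general there is an exact sequence
\[
0\longrightarrow \omega_C|_T(-q_n)\longrightarrow N_f\longrightarrow N_f|_{C'}\longrightarrow0 .
\]
Its first term has no cohomology, by Lemma \ref{L:acyclic} applied to $T$. Its last term is a perfect sheaf of rank one and degree $-1$ on a connected proper curve of arithmetic genus zero, so it has Euler characteristic zero. Therefore $H^0(C,N_f)$ and $H^1(C,N_f)$ have the same finite dimension $h$.

Flat deformations glue over fiber products of Artin rings, and there are no infinitesimal automorphisms. Schlessinger's criterion \cite{Sch} now gives a pro-representing ring with $h$ generators over $R$. The number of relations is at most the dimension $h$ of the obstruction space.
\end{proof}

\subsection{The divisor of a finite morphism}\label{SS:divisor}
Let $U\subset\mathscr X_A$ be open. Let $g:B\to U$ be a finite morphism, where $B$ is flat over $A$ and its special fiber is a reduced curve. The sheaf $g_*\OO_B$ is flat over $A$, and its reduction is Cohen--Macaulay of codimension one. It therefore has local free resolutions of length one, and its zeroth Fitting ideal defines a relative Cartier divisor on $U$.

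We call this the \emph{divisor of $g$}. It lifts the image cycle of the special fiber of $B$, commutes with base change, and is additive for disjoint unions.

\subsection{Rigidity}\label{SS:rigidity}
The holomorphic $2$-form prevents the node $q_n$ from being smoothed inside $X_0$.

\begin{lemma}\label{L:node}
If $C(\epsilon)\to X_0$ is a formal deformation of an admissible chain over $k[[t]]$, then $\epsilon_n=0$.
\end{lemma}
\begin{proof}
Suppose that $\epsilon_n=ct^e+\cdots$ with $c\ne0$. We work over $A=k[t]/(t^{e+1})$. Put $X_A=X_0\otimes_kA$, $z=f(q_n)$, and $D=D_1+\dots+D_n$.

The open subscheme of $C(\epsilon)\otimes A$ supported on $C'\setminus f^{-1}(z)$ is finite over $X_A\setminus\{z\}$. Let $\mathscr D$ be its divisor, and consider the line bundle
\[
M=\OO(\mathscr D-D\otimes_kA)\quad\text{on }X_A\setminus\{z\}.
\]
Modulo $t^e$ the node $q_n$ is not smoothed, so $C'$ deforms as a proper curve and $\mathscr D$ extends across $z$. Since $H^1(X_0,\OO_{X_0})=0$, it follows that $M$ is trivial modulo $t^e$. Hence $M$ is defined by a cocycle $1+t^e\mu$, with $\mu\in H^1(X_0\setminus\{z\},\OO)$.

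Now restrict $M$ to the punctured spectrum of $\widehat\OO_{X_A,z}$. As $f$ is unramified at $q_n$, there are formal coordinates $x,y$ in which the germ of $C(\epsilon)$ at $q_n$ is embedded as $xy=ct^e$, with $C_n$ given by $y=t=0$. The other points of $C'$ over $z$, and the divisor $D\otimes_k A$, contribute principal divisors. The contribution of $q_n$ to $\mathscr D$ has equation $y-ct^e/x$ on $\{x\ne0\}$ and is empty on $\{y\ne0\}$. So the restriction of $M$ is defined by the cocycle $1\pm ct^e/(xy)$.

The ring $\widehat\OO_{X_A,z}/(t^e)$ has depth two. Units on its punctured spectrum thus extend over the closed point and lift to $A$. Consequently a cocycle of the form $1+t^e\nu$ determines the class of $\nu$ through its line bundle. We conclude that the first arrow of the exact sequence
\[
H^1(X_0\setminus\{z\},\OO)\longrightarrow H^2_z(X_0,\OO)\longrightarrow H^2(X_0,\OO)
\]
sends $\mu$ to $\pm c/(xy)$.

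The second arrow is dual, through the residue pairing, to the map $H^0(X_0,\omega_{X_0})\to\widehat\omega_{X_0,z}$. The $2$-form of $X_0$ does not vanish at $z$, so the image of $1/(xy)$ in $H^2(X_0,\OO)$ is non-zero. This forces $c=0$, a contradiction.
\end{proof}

\begin{prop}\label{P:lift}
Let $f$ be an admissible chain. Assume that $f$ is unramified, or that $X_0$ is not uniruled. Then $f$ has a formal deformation over the ring of integers of a finite extension of the fraction field of $R$.
\end{prop}
\begin{proof}
The unramified case is contained in Proposition \ref{P:ring}. Suppose that $X_0$ is not uniruled. Since $\dim S\ge1$, it suffices to prove that $S/\varpi S$ is Artinian. For then $S$ is finite over $R$ and has a prime ideal not containing $\varpi$. We must thus show that every formal deformation $C(\epsilon)\to X_0$ of $f$ over $k[[t]]$ is trivial.

By Lemma \ref{L:node}, such a deformation is obtained by gluing a deformation of $f|_{C'}$ and a deformation of $f|_T$ along a section. The second one is trivial by Proposition \ref{P:ring}, because $f|_T$ is an unramified admissible chain.

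The first one is algebraizable. Each component of its geometric generic fiber maps onto a rational curve, and this curve is defined over $k$ because $X_0$ is not uniruled. All the $C_i$ in the specialization of one component therefore have the same image. As $D_1,\dots,D_n$ are distinct, no node of $C'$ is smoothed. Each $C_i$ then deforms to a family of morphisms $\PP^1\to D_i$ of degree one, which is the constant family of normalizations. The nodes $q_i$ with $i<n$ lie over the finite sets $D_i\cap D_{i+1}$, so they do not move.

Finally, the gluing section at $q_n$ maps into the intersection of two fixed transverse branches of $N$. It is constant as well.
\end{proof}

\section{From chains to entire curves}

We keep the notation of Section \ref{S:deformations}, and regard $\Pic(X)$ as a subgroup of $\Pic(X_0)$ by specialization. We first give a criterion for a lifted chain to be a Zariski dense entire curve, and then produce chains that satisfy it.

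\subsection{The criterion}

\begin{prop}\label{P:criterion}
Let $f:C\to X_0$ be an admissible chain. Assume that $f$ is unramified, or that $X_0$ is not uniruled. If
\[
[D_1+\dots+D_j]\notin\Pic(X)\qquad\text{for every }j\ge1,
\]
then $X$ contains a Zariski dense entire curve.
\end{prop}
\begin{proof}
After a finite extension of $R$, Proposition \ref{P:lift} and Lemma \ref{L:standard} give a morphism from $C(\epsilon)$ to the formal completion of $\mathscr X$ which extends $f$.

Suppose that $\epsilon_j=0$. Then $C_1\cup\dots\cup C_j$ lifts to a proper flat formal subscheme of $C(\epsilon)$. Its divisor, in the sense of Subsection \ref{SS:divisor}, is algebraizable and lifts $D_1+\dots+D_j$. This contradicts the hypothesis. So all the $\epsilon_j$ are non-zero, and by Lemma \ref{L:standard} the generic fiber is an entire curve $g:\A^{1,\an}_K\to X^{\an}$.

Suppose that $g$ is not Zariski dense. It then factors through the normalization of a curve in $X$, which is rational by \cite[Section 4.5]{Ber}. Write $g=\varphi\circ h$, where $\varphi:\PP^1\to X$ is algebraic and $h:\A^{1,\an}\to\PP^{1,\an}$ is analytic. Let $\zeta_i$ be the Gauss point of the disc $|w_i|\le1$. We claim that $h$ is injective on the ray $[\zeta_{n+1},\infty)$ of the Berkovich line.

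Let $i>n$. Since $f$ is unramified at $q_i$, the map $g$ embeds the open annulus that reduces to $q_i$. Hence $h$ is injective on the segment between $\zeta_i$ and $\zeta_{i+1}$. The reduction of $g$ at $\zeta_i$ is the birational morphism $C_i\to N$, and it factors through the reduction of $h$ at $\zeta_i$. The latter thus has degree one, and sends distinct tangent directions at $\zeta_i$ to distinct tangent directions at $h(\zeta_i)$. So $h$ is locally injective on the ray. As $\PP^{1,\an}$ is a tree, the claim follows.

The points $h(\zeta_i)$, $i>n$, are therefore pairwise distinct, and $\varphi$ has non-constant reduction at each of them. But the degrees of the non-constant reductions of $\varphi$, with respect to a relatively ample line bundle, add up to the degree of $\varphi$. There are only finitely many such points, a contradiction.
\end{proof}

\subsection{Jumps of the Picard number}

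\begin{thm}\label{T:K3}
Let $\mathscr X\to\Spec R$ be a smooth projective family of K3 surfaces. Assume that the special fiber $X_0$ is not uniruled and contains a nodal rational curve. If $\rho(X_0)>\rho(X)$, then $X=\mathscr X\otimes_RK$ contains a Zariski dense entire curve.
\end{thm}
\begin{proof}
Let $N$ be the nodal rational curve and let $P=\Pic(X)\otimes\Q$, a proper subspace of $\Pic(X_0)\otimes\Q$. If $[N]\notin P$, we apply Proposition \ref{P:criterion} to the admissible chain with $n=1$, all of whose components map to $N$.

Suppose that $[N]\in P$, and choose an ample class outside $P$. By the theorem of Bogomolov and Mumford, which holds in any characteristic \cite{BHT,LL}, every non-zero effective class on $X_0$ is represented by a sum of rational curves. Represent our ample class in this way. The resulting divisor is connected, meets $N$, and has a component whose class is not in $P$.

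There are thus sequences of rational curves $D_1,\dots,D_n=N$ in which consecutive terms meet and $[D_1]\notin P$. Take a shortest one. Its terms are distinct, non-consecutive terms are disjoint, and $[D_i]\in P$ for $i\ge2$.

Glue the normalizations of $D_i$ and $D_{i+1}$ over a point of $D_i\cap D_{i+1}$. The two gluing points on an intermediate component are distinct, because $D_{i-1}\cap D_{i+1}=\emptyset$. After exchanging $a$ and $b$ if necessary, the gluing point on the normalization of $N$ is different from $b$. Attaching further copies of this normalization as in Definition \ref{D:admissible} gives an admissible chain. Every class $[D_1+\dots+D_j]$ is congruent to $[D_1]$ modulo $P$, so Proposition \ref{P:criterion} applies.
\end{proof}

\begin{cor}\label{C:numberfield}
Let $X$ be a K3 surface over a number field. Assume that $X_{\overline\Q}$ has odd Picard number and contains a nodal rational curve. Then $X_{\C_v}$ contains a Zariski dense entire curve for all but finitely many places $v$ of ordinary reduction. In particular, this holds for a set of places of positive density.
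\end{cor}
\begin{proof}
At all but finitely many places, $X$ has good reduction and the nodal rational curve reduces to a nodal rational curve. An ordinary K3 surface over $\overline{\mathbb F}_p$ is not uniruled. It satisfies the Tate conjecture \cite{Ny}, and hence has even Picard number \cite[Chapter 17]{Hu}. So Theorem \ref{T:K3} applies. By \cite{BZ}, the ordinary places have density one after a finite extension of the number field.
\end{proof}

\begin{remark}
A general polarized complex K3 surface of genus at least three contains a nodal rational curve \cite{Chen}. The corollary therefore applies to all K3 surfaces over $\overline\Q$ of Picard number one in a dense Zariski open subset of each of these moduli spaces. Such surfaces have no elliptic fibration and only finitely many automorphisms.
\end{remark}

\subsection{Quartic surfaces}
Unramified chains give examples over every $K$.

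\begin{thm}\label{T:quartic}
There is a smooth quartic $X_0\subset\PP^3_k$ with the following property. If $\mathscr X\subset\PP^3_R$ is a quartic lifting $X_0$, and $X=\mathscr X\otimes_RK$ contains no line, then $X$ contains a Zariski dense entire curve. In particular, $\PP^3_K$ contains smooth quartics with Zariski dense entire curves.
\end{thm}
\begin{proof}
Let $N=\{x_3=Q(x_0,x_1,x_2)=0\}$ be an irreducible plane quartic with three nodes, for instance the standard Cremona transform of a general conic. Choose coordinates such that $(1:0:0:0)$ is a smooth point of $N$, and let $L=\{x_1=x_2=0\}$. Put
\[
X_0=\{Q+x_3(x_1G_1+x_2G_2)=0\},
\]
where $G_1,G_2$ are general quadratic forms. This surface contains $L$ and $N$.

We check that $X_0$ is smooth. On the plane $x_3=0$ it can be singular only at a node of $N$ where $x_1G_1+x_2G_2$ vanishes, and there is no such node. Off this plane, being singular imposes two conditions on $(G_1,G_2)$ at a point of $L$, and four conditions at any other point. Hence a general $X_0$ has no singular point.

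The line $L$ meets $N$ transversally, so the admissible chain with $D_1=L$ and $n=2$ is unramified. The class of $N$ is the hyperplane class. Thus $[D_1+\dots+D_j]$ belongs to $\Pic(X)$ only if $[L]$ does. In that case Riemann--Roch would give an effective divisor of degree one on $X$, that is, a line. So Proposition \ref{P:criterion} applies.

The quartics containing a line form a proper closed subset of the space of quartics, and the lifts of $X_0$ are Zariski dense in that space. This proves the last assertion.
\end{proof}

\part{Hyperbolic surfaces in projective space}\label{Part:hyp}

\section{Elliptic scrolls}\label{S:scrolls}

This section constructs, for every $d\ge5$ and in every characteristic, a surface of degree $d$ in $\PP^3_k$ whose only rational curves are lines. Each of these lines meets the others in at least two points.

\subsection{Scrolls of sections with a zero}
Let $E$ be an elliptic curve over $k$ and let $V$ be a vector bundle of rank two and degree $d\ge5$ on $E$. We take $V$ stable if $d$ is odd, and equal to the sum of two non-isomorphic line bundles of degree $d/2$ if $d$ is even; see \cite{At}.

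If a twist $V'=V\otimes M$ has degree $e>0$, then $h^0(V')=e$ and $h^1(V')=0$. If $e<0$, then $h^0(V')=0$. If $e=0$, then $h^0(V')\le1$, with equality for at most two line bundles $M$. Write $Z(u)$ for the divisor of zeros of a non-zero section $u$. Counting pairs formed by a divisor $Z$ and a section of $V'(-Z)$, we obtain, for $e>0$,
\begin{equation}\label{E:count}
\dim\{[u]\in\PP H^0(V')\ :\ \deg Z(u)=m\}\le e-m-1 .
\end{equation}

Let $W\subset H^0(V)$ be a general subspace of dimension four, and let $\PP^3=\PP W$ be the space of lines in $W$. The subspaces that fail to generate a given fiber $V_s$ have codimension three in the Grassmannian, so $W$ generates $V$. Hence
\[
Y=\{(s,[u])\in E\times\PP^3\ :\ u(s)=0\}
\]
is a $\PP^1$-bundle over $E$. The projection $\pi:Y\to\PP^3$ is finite, since its fiber over $[u]$ is $Z(u)$. The preimage of a general line is the zero scheme of a section of $\det V$, so $(\pi^*\OO(1))^2=d$.

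We put $\Sigma=\pi(Y)$. The image $\ell_s$ of the fiber over $s\in E$ is a line, called a \emph{ruling}. A point of $\ell_s$ is \emph{marked} if it lies on $\ell_t$ for some $t\ne s$.

\subsection{Rational curves on the scroll}

\begin{prop}\label{P:rational}
For general $W$, only finitely many points $[u]\in\PP^3$ satisfy $\deg Z(u)\ge3$, and every rational curve in $\Sigma$ is a ruling.
\end{prop}
\begin{proof}
By \eqref{E:count}, the sections with at least three zeros have codimension at least three in $\PP H^0(V)$. This gives the first assertion.

Let $A$ be a line bundle of degree two. For $Z\in|A|$, the subspace $H^0(V(-Z))$ is non-zero and has codimension four in $H^0(V)$. The condition $W\cap H^0(V(-Z))\ne0$ thus defines an irreducible Schubert divisor. The subspace varies with $Z$, because a non-zero section has finitely many zeros, and so the Schubert divisor varies too. The $W$ that satisfy the condition for all $Z\in|A|$ therefore have codimension at least two. Since $A$ depends on one parameter, a general $W$ satisfies it, for each $A$, for only finitely many $Z\in|A|$.

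Now let $\Gamma\subset\Sigma$ be a rational curve. Over a dense open subset of $\Gamma$, the divisors $Z(u)$ form a flat family of degree one or two. Their linear equivalence class is constant, as $\Gamma$ is rational. In degree one this means that $Z(u)$ is constant. In degree two the same follows from the previous paragraph. So $\Gamma$ is a ruling.
\end{proof}

\subsection{Marked points}

\begin{prop}\label{P:marked}
For general $W$, the following assertions hold.
\begin{enumerate}
\item\label{I:distinct} The rulings $\ell_s$ and $\ell_t$ are distinct for $s\ne t$.
\item\label{I:two} Every ruling meets only finitely many others, and has at least two marked points.
\item\label{I:three} All but finitely many rulings have at least three marked points.
\end{enumerate}
\end{prop}
\begin{proof}
The equality $\ell_s=\ell_t$ means that $W\to V_s\oplus V_t$ has rank two. This condition has codimension four, which proves (\ref{I:distinct}).

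Fix $s\in E$, and put $V'=V(-s)$ and $e=d-2\ge3$. The ruling $\ell_s$ is the projectivization of the pencil $W_s=W\cap H^0(V')$. The map $W\mapsto W_s$, defined where $W$ generates $V_s$, is a fibration over $\Gr(2,H^0(V'))$, which has dimension $2e-4$. If $u,v$ is a basis of $W_s$ and $t\ne s$, then $\ell_t$ meets $\ell_s$ exactly when $u\wedge v\in H^0(\det V')$ vanishes at $t$. The intersection point is the member of the pencil that vanishes at $t$.

Call a pencil \emph{bad} if it has a basis $u,v$ such that either $u\wedge v=0$, or every zero of $u\wedge v$ lies in $Z(u)\cup\{s\}$. If (\ref{I:two}) fails for $\ell_s$, then $W_s$ is bad. It suffices to show that the bad pencils have codimension at least two for all but finitely many $s$, and positive codimension for every $s$.

Suppose first that $e=3$. By stability, line subbundles of $V'$ have degree at most one. So a non-zero section has at most one zero, and independent sections have non-zero wedge product. Every element of $\bigwedge^2H^0(V')$ is decomposable, and hence the wedge product identifies $\Gr(2,H^0(V'))$ with the plane $|\det V'|$. A bad pencil corresponds to a divisor whose support has at most one point other than $s$. There are finitely many such divisors in $|\det V'|$, as required.

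Suppose now that $e\ge4$, and count bad pencils according to $m=\deg Z(u)$. Given $u$, there are finitely many possibilities for $u\wedge v$ up to a scalar. The kernel of $v\mapsto u\wedge v$ is $H^0(\OO_E(Z(u)))$, of dimension $\max(m,1)$. So for a given $[u]$ the pencil depends on at most $\max(m,1)-1$ parameters. For $m\ge1$, the estimate \eqref{E:count} gives a family of dimension at most $e-2$, hence of codimension at least $e-2\ge2$. For $m=0$ it gives codimension at least $e-3\ge1$. In this last case $u\wedge v$ is non-zero with divisor $e\cdot s$, so $\det V\simeq\OO_E(d\cdot s)$. This happens for only finitely many $s$, and (\ref{I:two}) follows.

The divisors of the sections $u\wedge v$ fill a subset of $|\det V'|$ of dimension at least two. We have seen this for $e=3$, and for $e\ge4$ it suffices to fix $u$ without zeros and vary $v$. The divisors with at most two points other than $s$ in their support form a subset of dimension at most one. Hence, for general $W$ and general $s$, the ruling $\ell_s$ meets at least three other rulings. By Proposition \ref{P:rational}, only finitely many rulings contain a point that lies on three rulings. This proves (\ref{I:three}).
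\end{proof}

\begin{cor}\label{C:form}
For general $W$, there is a form $G_0$ of degree $d$ on $\PP^3_k$ such that every ruling has at least two marked points outside $\{G_0=0\}$.
\end{cor}
\begin{proof}
Vanishing at two distinct points imposes two conditions, and pairs of marked points on a common ruling depend on one parameter. So a general form vanishes at no more than one marked point of each ruling. It also vanishes at no marked point of the finitely many rulings that have only two.
\end{proof}

\section{Smoothing the scrolls}

We now lift the scroll to the ring $\Lambda$ of Subsection \ref{SS:conventions} and perturb its equation. We fix $W$ and $G_0$ as in Section \ref{S:scrolls}.

\subsection{Lifting the scroll}
The curve $E$ and the bundle $V$ lift to $\Lambda$, and so does a basis of $W$, because $H^1(E,V)=0$. We obtain a smooth projective $\Lambda$-scheme $\mathscr Y$ and a finite morphism $\pi:\mathscr Y\to\PP^3_\Lambda$ lifting $Y\to\PP^3_k$. The cycle $\pi_*[\mathscr Y]$ is the divisor of a form $F$ of degree $d$ with coefficients in $\Lambda$. The zero set of $\bar F$ is $\Sigma$.

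\begin{lemma}\label{L:branch}
Let $x$ be a marked point of $\ell_s$, and write $\widehat\OO_{\PP^3_\Lambda,x}=\Lambda[[x_1,x_2,x_3]]$. In this ring, $F$ is divisible by a non-unit $\phi$ whose reduction does not vanish identically on $\ell_s$.
\end{lemma}
\begin{proof}
Choose $y=(t,x)\in Y$ with $t\ne s$. The homomorphism $\widehat\OO_{\PP^3_\Lambda,x}\to\widehat\OO_{\mathscr Y,y}$ is finite, and its target is a domain of dimension one less than its source. Its kernel is therefore a prime of height one in a regular local ring. Let $\phi$ be a generator. It divides $F$.

If $\bar\phi$ vanished on the germ of $\ell_s$, then by the lying-over theorem $\pi^{-1}(\ell_s)$ would have positive dimension at $y$. But Proposition \ref{P:marked} shows that $\pi^{-1}(\ell_s)$ is the union of the fiber over $s$ and a finite set.
\end{proof}

\subsection{Hyperbolicity}

\begin{thm}\label{T:hyp}
Let $d\ge5$, and let $F$ and $G_0$ be as above. For every $\varepsilon\in\mm\setminus\{0\}$ and every form $G$ of degree $d$ over $\Ko$ with $\bar G=G_0$, the surface
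\[
X=\{F+\varepsilon G=0\}\subset\PP^3_K
\]
is hyperbolic. Consequently, the smooth hyperbolic surfaces of degree $d$ contain a non-empty open subset of the space of surfaces of degree $d$, for the topology of $K$.
\end{thm}
\begin{proof}
Let $f$ be an entire curve in $X$, normalized as in Lemma \ref{L:disc}. Its reduction is a non-constant morphism $\bar f:\A^1_k\to\Sigma$. By Proposition \ref{P:rational}, the image lies in a ruling $\ell_s$, and it omits at most one point of $\ell_s$. By Corollary \ref{C:form}, it contains a marked point $x$ with $G_0(x)\ne0$. After a translation we may assume that $\bar f(0)=x$.

In affine coordinates over $\Lambda$ centered at $x$, the curve is given by a triple $\xi\in\Ko[[z]]^3$ whose constant terms lie in $\mm$. Substitution of $\xi$ is a homomorphism $\Lambda[[x_1,x_2,x_3]]\to\Ko[[z]]$, compatible with reduction. Write $F=\phi\psi$ as in Lemma \ref{L:branch}. Then
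\[
\phi(\xi)\,\psi(\xi)=-\varepsilon\,G(\xi).
\]
Since $G_0(x)\ne0$, the series $G(\xi)$ is a unit of $\Ko[[z]]$. So the right-hand side has no zero in the open unit disc.

On the other hand, the reduction of $\phi(\xi)$ is $\bar\phi(\bar\xi)\in k[[z]]$. Its constant term is zero because $\phi$ is not a unit. It is non-zero because $\bar\phi$ does not vanish on $\ell_s$ and $\bar\xi$ is not constant. By the Weierstrass preparation theorem, $\phi(\xi)$ has a zero in the open unit disc. This is a contradiction.

For fixed $\varepsilon$, the forms $F+\varepsilon G$ fill an open ball. The ball is Zariski dense, so its smooth members form a non-empty open subset.
\end{proof}

The bound $d\ge5$ is optimal. Surfaces of degree at most three contain lines, and quartics contain rational curves by the theorem of Bogomolov and Mumford and specialization. Theorem \ref{T:quartic} shows that in degree four even the algebraic degeneracy of entire curves fails.

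\begin{cor}
Let $L$ be the algebraic closure of $\Q$ or of $\mathbb F_p(t)$. For every $d\ge5$ there is a smooth surface of degree $d$ in $\PP^3_L$ that contains no rational curve.
\end{cor}
\begin{proof}
Take for $K$ the completion of $L$ at a non-archimedean place. The open set of Theorem \ref{T:hyp} contains surfaces defined over the dense subfield $L$, and a rational curve would give an entire curve.
\end{proof}

\end{document}
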